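# Isoparametric submanifolds in products of arbitrarily many space forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the isoparametric submanifolds, of any codimension and not necessarily complete, in products of any number of simply connected space forms of arbitrary curvatures. The list is explicit unless two spherical factors both have dimension 7, both 15, or both 31. In those cases the problem is reduced to a system of polynomial equations.

## 1. Introduction

Let $M=M_0\times M_1\times\dots\times M_k$. Here $M_0=\mathbb R^{n_0}$ may be a point. For $i\ge1$, $M_i$ is the simply connected space form of dimension $n_i\ge2$ and curvature $\kappa_i\ne0$, and we put
$$c_i=(n_i-1)\sqrt{|\kappa_i|}.$$
Following [HLO], a connected submanifold is *isoparametric* if it has flat normal bundle and totally geodesic sections, and its nearby parallel submanifolds have constant mean curvature in radial directions.

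### Previous results

- Chen, Liu and Yang [CLY] classified isoparametric submanifolds in products of **two** space forms of curvature $0,\pm1$, except for hypersurfaces in $S^n\times S^m$ and $H^n\times H^m$. This extended work of Urbano, Gao–Ma–Yao, Tan–Xie–Yan and de Lima–Pipoli [dLP].
- Li, Tan and Yao [LTY] settled hypersurfaces in $H^n\times H^m$.
- Wang [Wa] described codimension-one isoparametric foliations of $S^n\times S^n$ by polynomials of bidegree $(g,g)$. He treated $g\le2$, and hence the cases $n=3$ and $n\neq4$ even.
- For more factors, the known results concern homogeneous submanifolds [DDO, Ko], inhomogeneous examples [DS], and splittings of global foliations in nonnegative curvature [Ly, Wie].

### New results

A *Cartan–Münzner (CM) polynomial* on $\mathbb R^{n+1}$, of degree $g$ and multiplicities $m_\pm\ge1$, is a homogeneous polynomial $f$ with
$$|\nabla f|^2=g^2|x|^{2g-2},\qquad \Delta f=\tfrac12g^2(m_--m_+)|x|^{g-2},\qquad n-1=\tfrac12g(m_++m_-).$$
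A *multi-CM polynomial* is a polynomial $F(x_1,\dots,x_k)$, homogeneous of degree $g_i\ge1$ in $x_i\in\mathbb R^{n_i+1}$, with the following property: freezing all variables but one at unit vectors gives a CM polynomial, always with the same $(m_+,m_-)$. We identify round spheres with unit spheres by scaling.

**Theorem A.** *A submanifold $L\subset M$ is isoparametric if and only if the factors of $M$ can be partitioned into blocks so that $L$ is an open part of a product of submanifolds, one in each block, of the following types.*

**(I)** *A complete isoparametric submanifold of a single factor. A point and the whole factor are allowed.*

**(II)** *The block consists of hyperbolic factors, say $M_1,\dots,M_l$, and possibly $M_0$. The submanifold is $\mathbf b^{-1}(C\times A)$, where:*
- *$\mathbf b=(\mathrm{id}_{M_0},b_1,\dots,b_l)$, with $b_i$ a Busemann function on $M_i$, so that $\Delta b_i=c_i$;*
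- *$C$ is a compact isoparametric submanifold, possibly a point, of a linear subspace $E$ orthogonal to $\mathbf c=(0,c_1,\dots,c_l)$;*
- *$A$ is an affine subspace of $E^\perp$.*

**(III)** *The block consists of two hyperbolic factors of equal dimension. The submanifold is $\{(x,y):d(\varphi(x),y)=t\}$, with $\varphi$ a homothety and $t>0$.*

**(IV)** *The block consists of at least two spheres. The submanifold is a regular level of a multi-CM polynomial.*

**Theorem B.** *Let $F$ be a multi-CM polynomial on a product of $k\geq 2$ spheres, in which none of the dimensions $7,15,31$ occurs twice. Up to sign, permutation of the variables, and orthogonal transformations of each variable, $F$ is one of the following.*

**(a)** *$\langle x,y\rangle$ on $S^n\times S^n$.*

**(b)** *$2\sum_{i=1}^p\langle E_ix,y\rangle^2-|x|^2|y|^2$ on $S^n\times S^n$, where $E_i^TE_j+E_j^TE_i=2\delta_{ij}$ and $2\le p\le n-1$.*

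**(c)** *$\langle\chi(x),y\rangle$ on $S^7\times S^4$ or $S^{15}\times S^8$, where $\chi$ is the Hopf map.*

**(d)** *$\mathrm{Re}(q_1\cdots q_k)$ on $(S^3)^k\subset\mathbb H^k$.*

**(e)** *$\langle a,qb\bar q\rangle$, where $q=q_1\cdots q_l$ with $q_i\in S^3$, and each of $a,b\in S^2\subset\mathrm{Im}\,\mathbb H$ is either a variable or a constant.*

Each of these is visibly multi-CM. Family (b) is due to Cui; see [Wa]. Type (II) contains examples from [dLP] and [DS]. What is new is that the lists are complete.

Isoparametric submanifolds of a single space form are classified. Hence **Theorems A and B classify all isoparametric submanifolds of $M$ whenever none of $S^7,S^{15},S^{31}$ occurs twice.** This covers all products of hyperbolic and Euclidean spaces, and all $S^n\times S^m$ with $n\neq m$. For two factors, the exception in [CLY] shrinks to hypersurfaces in $S^7\times S^7$, $S^{15}\times S^{15}$ and $S^{31}\times S^{31}$.

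We do not classify multi-CM polynomials in the excluded cases. The exclusions of 7 and 15 are necessary:

- On $S^7\times S^7$ one can compose octonion multiplication with any CM polynomial.
- On $S^{15}\times S^{15}$ there is $\langle\chi(x),\chi(y)\rangle$. If it had the form (b), the complex structure $E_2E_1^{-1}$ would commute with the Clifford system defining $\chi$. That system generates all real $16\times16$ matrices, so this is impossible.

The second example is missing from [Wa, Theorem (C)], so we do not use that theorem. We know no extra example for 31.

The growth of Jacobi determinants in imaginary directions is used in [CLY]. A two-parameter factorization of them is used in [LTY], for constant-angle hypersurfaces in two factors. We combine these ideas. Section 6.3 adapts an idea of Wood [Wo].

## 2. Reduction to flat sections

By [HLO, Proposition 2.3 and Theorem 2.4], $L$ is isoparametric exactly when it is locally a fibre of a Riemannian submersion $\pi:U\to\Sigma$, with $U\subset M$ open and connected, such that:

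- the horizontal distribution $\mathcal H$ is integrable;
- the mean curvature field of the fibres is basic.

The leaves of $\mathcal H$ are the sections. In coordinates on $\Sigma$, the second condition reads $\Delta\pi^a=h^a(\pi)$.

Along one section the mean curvature field is computed from Jacobi fields, so it is real analytic. Thus the $h^a$ are analytic in normal coordinates. By elliptic regularity, $\pi$ and $L$ are analytic.

Isoparametric submanifolds of a space form extend to complete, properly embedded ones [T, Wil, Wu]. So all models in Theorem A are closed analytic submanifolds, and it suffices to identify an open part of $L$. Analytic identities for $\pi$ may be checked on any open subset of $U$, so we shrink $U$ freely.

Suppose $\mathcal H$ is invariant under the projection onto a proper group of factors. Then $L$ is locally a product $L'\times L''$. Its normal bundle, sections, parallel submanifolds and mean curvature split, so $L'$ and $L''$ are isoparametric. By induction on the number of factors we may therefore assume:

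$(*)$ *$M$ has at least two nontrivial factors, and $\mathcal H$ has no such invariance on any open set.*

Write $\mathrm{pr}_j$ for the projection onto $TM_j$.

**Lemma 1.** *$\dim\mathrm{pr}_j\mathcal H\le1$ for all $j\ge1$.*

*Proof.* Suppose not, and work where this dimension takes its maximum $d\ge2$. Let $\mathfrak m$ be the orthogonal complement of $\mathcal H_p\cap\ker \mathrm{pr}_j$ in $\mathcal H_p$.

The operators $R(\xi,\eta)$, for $\xi,\eta\in\mathcal H_p$, preserve $\mathcal H_p$ and commute with $\mathrm{pr}_j$. On $\mathrm{pr}_j\mathcal H_p$ they span $\mathfrak{so}(d)$. Hence $|\mathrm{pr}_j\xi|=a|\xi|$ on $\mathfrak m$ for some $a\in(0,1]$. Moreover $\mathfrak m$ is tangent to an irreducible de Rham factor $\Sigma'$ of $\Sigma$, of constant curvature $a^2\kappa_j$. There are finitely many nonflat factors, so $\Sigma'$ and $a$ are locally independent of $p$.

Restrict the map $U\to\Sigma'$ to an $M_j$-slice and multiply the metric of $\Sigma'$ by $a^{-2}$. This gives a Riemannian submersion onto a space of curvature $a^4\kappa_j$. By O'Neill's formula, $3|A_XY|^2=\kappa_j(a^4-1)$ for orthonormal horizontal $X,Y$. If $\kappa_j>0$, this forces $a=1$.

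Let $\kappa_j=-\mu^2$. Along a horizontal geodesic, in a parallel frame, the vertical spaces are spanned by Jacobi fields $e^{\mu t}v^++e^{-\mu t}v^-$. So the vertical projection is a rational function $\Pi(w)$ of $w=e^{-2\mu t}$. Its real values are orthogonal projections, so it is regular at $w=0$. For small $t$,
$$4\mu^2w^2|\Pi'(w)|^2=|d\Pi/dt|^2=\tfrac23(d-1)\kappa_j(a^4-1).$$
This identity of rational functions also holds at $w=0$, so again $a=1$.

Thus $\mathfrak m\subset TM_j$ and $\mathcal H$ is $\mathrm{pr}_j$-invariant, contrary to $(*)$. ∎

The sections are therefore flat, and we take $\Sigma\subset\mathbb R^r$. Identify $\xi\in\mathbb R^r$ with the horizontal field $\nabla\langle\pi,\xi\rangle$. Then $\nabla\xi$ is symmetric, and $\nabla_\eta\xi=0$ for $\eta\in\mathbb R^r$.

By $(*)$, after shrinking $U$, each $\mathrm{pr}_i\mathcal H$ with $i\geq1$ is spanned by a unit field $e_i$. Put
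$$V_0=TM_0\oplus\bigoplus_{i\geq 1}\mathbb Re_i\supset\mathcal H,\qquad V_i=TM_i\cap e_i^\perp ,$$
and let $\Pi_i$ be the projection onto $V_i$.

Call $\xi\in\mathbb R^r$ *positive* if $a_i:=\langle\xi,e_i\rangle>0$ on $U$ for all $i\ge1$. Any $\xi$ with all $a_i(p)\ne0$ becomes positive after changing signs of the $e_i$ and shrinking $U$ around $p$. For positive $\xi$ we have $e_i=\mathrm{pr}_i\xi/|\mathrm{pr}_i\xi|$, so
$$\nabla_X\xi=0\ \Longrightarrow\ \nabla_Xe_i=0\text{ for all }i.\tag{1}$$

## 3. Exponents of the Jacobi determinant

Let $\mu_i=\sqrt{-\kappa_i}$, taken positive or positive imaginary. For a section $X$ of $V_0$ put $X_i=\langle X,e_i\rangle$. Solving the Jacobi equation shows that the Jacobian of $q\mapsto\exp_qX(q)$ at $p$ is
$$J_p(X)=\det\Big[\Pi_0(1+\nabla X)+\sum_{i\ge1}\big(\cosh(\mu_iX_i)\,\Pi_i+\mu_i^{-1}\sinh(\mu_iX_i)\,\nabla e_i\big)\Big].$$
Expanding by rows gives
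$$J_p(X)=\sum_{|m_i|\le n_i-1}C_m\exp\Big(\sum_i m_i\mu_iX_i\Big),\tag{2}$$
where each $C_m$ is a polynomial in $\Pi_0\nabla X$ with coefficients depending on $p$.

The *exponents* of an exponential polynomial $\sum_\tau p_\tau(t)e^{\tau t}$ are the $\tau$ with $p_\tau\neq0$. They are determined by the function, and the same holds in two variables.

Put $D_p(t)=J_p(t\xi)$. For small $t$ this is the Jacobian of the flow of $\xi$, so $D_p'/D_p=\langle h(\pi(p)+t\xi),\xi\rangle$. Hence **$D_p$ depends only on $\pi(p)$.**

We distinguish two cases.

- **Case S: some factor is a sphere.** Let $I$ be the set of spherical factors and let $B=0$. The *height* of an exponent is its imaginary part.
- **Case H: no factor is a sphere.** Call $M_i$ *horospherical* if $e_i=\pm\nabla b_i$ for a fixed Busemann function $b_i$. Let $B=\sum c_i\nabla b_i$, summed over the horospherical factors. Let $I$ be the set of the other hyperbolic factors. The *height* of an exponent is the exponent itself.

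For a horospherical factor, $\nabla e_i=\pm\mu_i\Pi_i$, so only $m_i=\pm(n_i-1)$, with that same sign, occurs in (2). In both cases the $m$-th exponent in (2) therefore has height
$$\langle B,X\rangle+\sum_{i\in I}\frac{m_i}{n_i-1}\,c_iX_i.\tag{3}$$

Set $Z=\sum_{i\in I}c_ie_i$. For positive $\xi$, the heights of the exponents of $D_p$ lie between $\langle B-Z,\xi\rangle$ and $\langle B+Z,\xi\rangle$.

**Lemma 2.** *Let $\xi$ be positive. For $p$ in a dense open subset of $U$, both bounds are attained.*

*Proof in Case S.* The terms with $m_i=n_i-1$ for all $i\in I$ add up to $e^{\sqrt{-1}\langle Z,\xi\rangle t}$ times an exponential polynomial with real exponents. Its value at $t=0$ is $\det\frac12(1+\Omega^{-1}S)$. Here $S$ is the compression of $\nabla\xi$ to $\bigoplus_{i\in I}V_i$, and $\Omega=\mu_ia_i$ on $V_i$.

Since $S$ is symmetric and $\Omega/\sqrt{-1}$ is positive definite, $\Omega^{-1}S$ has purely imaginary eigenvalues. So this value is nonzero. Complex conjugation gives the lower bound.

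*Proof in Case H.* Put $\rho=\langle\pi,\xi\rangle$.

**Step 1: $\rho$ is an envelope of Busemann functions.** Let $a_0=\mathrm{pr}_0\xi$ and $a=(a_0,a_1,\dots,a_k)$, so that $|a|=|\xi|$. Let $y_i(q)\in\partial_\infty M_i$ be the forward endpoint of the geodesic with initial vector $e_i(q)$. Put $z=(a,y)$.

Choose $p$ such that $z$ has constant rank near $p$, and $dy_i(p)\ne0$ for every nonconstant $y_i$. By analyticity such points form a dense open set. Near $p$, the map $z$ is a submersion with connected fibres onto a manifold $\mathcal Z$.

Write the metric of $M_i$ as $\mu_i^{-2}(du_i^2+e^{-2u_i}|dx_i|^2)$, with $(x_i,u_i)=0$ at $p$ and $y_i(p)=\infty$. Give the boundary point $y/|y|^2$ the coordinate $y\in\mathbb R^{n_i-1}$. Put $w_i=a_i/\mu_i$ and
$$\beta(q,z)=\langle a_0,q_0\rangle+\sum_iw_i\Big[u_i-\log\big(1-2\langle x_i,y_i\rangle+|y_i|^2(|x_i|^2+e^{2u_i})\big)\Big].$$
The bracket, divided by $\mu_i$, is minus a Busemann function centred at $y_i$. Therefore
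$$|\nabla_q\beta|=|\xi|,\qquad \Delta_q\beta=-\sum c_ia_i,\qquad \nabla\rho(q)=\nabla_q\beta(q,z(q)).$$
The bracket has the expansion
$$u_i+2\langle x_i,y_i\rangle-(|x_i|^2+e^{2u_i})|y_i|^2+2\langle x_i,y_i\rangle^2+O(|y_i|^3).\tag{4}$$

The function $\rho(q)-\beta(q,z(q))$ is constant on the fibres of $z$; call it $\psi(z)$. Set $\Phi=\beta+\psi$ on $M\times\mathcal Z$. Differentiating $\rho(q)=\Phi(q,z(q))$ gives
$$\partial_z\Phi(q,z(q))=0.\tag{5}$$

Fix a chart of $\mathcal Z$. At $z=z(p)$, and for all $q\in M$, define
$$P(q)=-\partial_z^2\Phi,\qquad \mathcal M(q)=\partial_q\partial_z\Phi,\qquad G(q)=\mathcal M\mathcal M^*.$$
By (4), $G$ is the positive definite form $|\dot a|^2+4\sum a_i^2e^{2u_i}|\dot y_i|^2$ on $T_{z(p)}\mathcal Z$. So $\mathcal M$ is surjective. By (5) and a dimension count, the fibre of $z$ through $p$ is open in $\{q:\partial_z\Phi(q,z(p))=0\}$.

On this fibre, differentiating (5) gives $\mathcal M=P\,dz$. Hence $P$ is invertible there, and
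$$\Delta\rho=-\sum c_ia_i+\mathrm{tr}(P^{-1}G).$$
Differentiating $|\nabla_q\Phi|^2=|\xi|^2$ twice in $z$ shows that the derivative of $P$ along $\xi$ is $G$. So for $q$ in the fibre with $u=0$,
$$D_q(t)=e^{-t\sum c_ia_i}\,\frac{\det(P(q)+\Gamma(t))}{\det P(q)},\qquad \Gamma(t)=t|\dot a|^2+2\sum_iw_i(e^{2\mu_ia_it}-1)|\dot y_i|^2 .\tag{6}$$
Both sides are entire in $t$, so this holds for all $t$.

**Step 2: a quartic identity.** Let $T\subset\bigoplus\mathbb R^{n_i-1}$ be the image of $dy(p)$. Let $S$ be its orthogonal complement for the inner product $\sum w_i\langle x_i,y_i\rangle$. Fix $x\in S$. Let $p_s$ be the point with $x$-coordinates $sx$ and with its other coordinates equal to those of $p$.

By (4), $\partial_z\Phi(p_s,z(p))=0$. So for small $s$ the curve $p_s$ lies in the fibre of $z$. There $e_i$ is parallel to $\partial_{u_i}$, so the curve is orthogonal to $V_0\supset\mathcal H$. Thus $\pi(p_s)=\pi(p)$ and $D_{p_s}=D_p$.

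As $t\to\infty$ we have $\Gamma(t)^{-1}\to0$, so (6) gives $\det P(p_s)=\det P(p)$. Consequently $\det(P(p_s)+\Gamma(t))$ is independent of $s$. This holds for all real $s$, because $P(p_s)$ is a quadratic polynomial in $s$.

Choose $t_1$ with $P(p)+\Gamma(t_1)>0$. Then $Q_s=P(p_s)+\Gamma(t_1)$ is never singular, so it is positive definite for all $s$. The form $\Gamma'=\Gamma(t_1+1)-\Gamma(t_1)$ is positive definite, and
$$1+\mathrm{tr}(\Gamma'^{-1}Q_s)\le\det(1+\Gamma'^{-1}Q_s)=\text{const}.$$
So $Q_s$ is bounded, and its $s^2$-coefficient vanishes. By (4), this says
$$\sum_iw_i\big(|x_i|^2|y_i|^2-2\langle x_i,y_i\rangle^2\big)=0\qquad(x\in S,\ y\in T).\tag{7}$$

**Step 3: $T$ is a sum of factors.** Let $K$ be the set of $i$ such that both $S$ and $T$ project nontrivially to $\mathbb R^{n_i-1}$. Every other summand lies in $S$ or in $T$. So $\bigoplus_{i\in K}\mathbb R^{n_i-1}=S'\oplus T'$ with $S'\subset S$ and $T'\subset T$. Suppose $K\ne\emptyset$.

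Take $x\in S'$ with $x_i\ne0$ for all $i\in K$. As a form in $y$, the left side of (7) is negative definite on $\bigoplus_{i\in K}\mathbb Rx_i$. This space therefore meets $T'$ trivially, and so $\dim S'\ge|K|$.

Now take $y\in T'$ with $y_i\neq0$ for all $i\in K$. The $|K|$ linear forms $x\mapsto w_i\langle x_i,y_i\rangle$ have sum zero on $S'$. So they have a common zero $x\ne0$ in $S'$. This contradicts (7).

Hence $K=\emptyset$, and $T=\bigoplus_{i\in I^+}\mathbb R^{n_i-1}$, where $I^+$ is the set of $i$ with $y_i$ nonconstant.

**Step 4: growth.** Complete $(\dot y_i)_{i\in I^+}$ by further coordinates $\dot z'$ to linear coordinates on $T_{z(p)}\mathcal Z$. For $t\geq1$, the form $\Gamma(t)$ is bounded below by a positive multiple of
$$|\dot z'|^2+\sum_{i\in I^+}e^{2\mu_ia_it}|\dot y_i|^2,$$
and above by a multiple of $t$ times this form. By (6), the largest exponent of $D_p$ is
$$\sum_{i\in I^+}c_ia_i-\sum_{i\notin I^+}c_ia_i.$$
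If $i\notin I^+$, then $e_i=-\nabla b_i$. If $i\in I^+\setminus I$, then $e_i=\nabla b_i$. So this exponent is $\langle B+Z,\xi\rangle$. Replacing $\xi,e_i$ by $-\xi,-e_i$ gives the lower bound. ∎

## 4. Separation of the factors

**Lemma 3.** *Let $\xi$ be positive and let $p$ be as in Lemma 2. Let $Y$ be a vertical section of $V_0$ with $\nabla_YY=\nabla_Y\xi=0$. Then $\langle Z,Y\rangle(p)=0$, and every exponent of $s\mapsto J_p(sY)$ has height $\langle B,Y\rangle$.*

*Proof.* The flow of $Y$ is $\exp(sY)$. It preserves $\pi$, and $\xi$ is parallel along it. In each curved factor $Y$ and $\xi$ are tangent to the same geodesic. Hence $\exp(t\xi)\circ\exp(sY)=\exp(sY+t\xi)$, and
$$J_p(sY+t\xi)=J_p(sY)\,D_p(t).$$

Let $\sigma$ be an exponent of $J_p(sY)$; there is one because $J_p(0)=1$. Let $\tau_\pm$ be exponents of $D_p$ of heights $\langle B\pm Z,\xi\rangle$. Then $(\sigma,\tau_\pm)$ is an exponent of the left side, so it comes from some index $m$ in (2).

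Since all $a_i>0$, (3) forces $m_i=\pm(n_i-1)$ for $i\in I$. Thus the height of $\sigma$ equals both $\langle B+Z,Y\rangle$ and $\langle B-Z,Y\rangle$. ∎

**Proposition 4.** *The vector $d\pi(B)$ is constant. If $I\neq\emptyset$, then $M=\prod_{i\in I}M_i$ and $r=1$, and a constant multiple $\rho$ of $\pi$ satisfies*
$$|\nabla_i\rho|=c_i,\qquad\Delta_i\rho=c_i^2\,h(\rho)\tag{8}$$
*for a single analytic function $h$. Here $\nabla_i$ and $\Delta_i$ act on the factor $M_i$.*

*Proof.* Start with a positive vector and, after shrinking, choose a basis of positive vectors. Work where Lemma 2 holds for each basis vector $\xi$.

The numbers $\langle B\pm Z,\xi\rangle$ are determined by $D_p$, so they are constant along fibres. By (1) they are also constant in horizontal directions. Hence $d\pi(B)$ and $\zeta=d\pi(Z)$ are constant.

For any $X$, the vector $\nabla_XZ$ is orthogonal to $V_0$. So for all $\xi\in\mathbb R^r$,
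$$0=X\langle Z,\xi\rangle=\langle Z,\nabla_X\xi\rangle=\langle\nabla_Z\xi,X\rangle .$$
Let $Y=Z-\zeta$ be the vertical part of $Z$. Then $\nabla_Y\xi=0$ for all $\xi$, and (1) gives $\nabla_YY=0$. By Lemma 3, $|Y|^2=\langle Z,Y\rangle=0$. So $Z$ is horizontal.

By continuity we have shown the following. For every $p$ and every $\xi\in\mathcal H_p$ with all $\langle\xi,e_i\rangle\ne0$,
$$\sum_{i\in I}c_i\,\mathrm{sign}\langle\xi,e_i\rangle\,e_i\in\mathcal H_p.\tag{9}$$

Fix $j\in I$. Let $\alpha\subset I$ consist of the $i$ for which $\langle\cdot,e_i\rangle$ and $\langle\cdot,e_j\rangle$ are proportional on $\mathcal H_p$. Choose signs so that the ratios are positive. Subtracting the values of (9) on the two sides of a generic point of their common kernel gives
$$Z_\alpha=\sum_{i\in\alpha}c_ie_i\in\mathcal H_p.$$
A vector of $\mathcal H_p$ orthogonal to $Z_\alpha$ is orthogonal to every $e_i$ with $i\in\alpha$. So $\mathcal H_p$ is invariant under the projection onto $\prod_{i\in\alpha}M_i$.

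There are finitely many subsets $\alpha$, and the condition is closed, so one $\alpha$ works on an open set. By $(*)$, $M=\prod_{i\in\alpha}M_i$. Therefore $r=1$, and $Z=\nabla\rho$ for a constant multiple $\rho$ of $\pi$.

Now $|\nabla_i\rho|=c_i$ is constant, so $\nabla_{e_i}\nabla\rho=0$. Lemma 3 applies to $Y=e_i/c_i-e_j/c_j$. Here $B=0$ and $\Pi_0\nabla Y=0$, and the $\mu_i$ are all real or all imaginary. Thus $J_p(sY)$ has constant coefficients, and its only exponent is $0$. So it is constant, and
$$0=\mathrm{div}\,Y=\Delta_i\rho/c_i^2-\Delta_j\rho/c_j^2.$$
Since $\Delta\rho$ is an analytic function of $\rho$, (8) follows. ∎

## 5. Proof of Theorem A

**The case $I=\emptyset$.** Here $V_0$ is the integrable horizontal distribution of the Riemannian submersion $\mathbf b$, and
$$\Delta(\phi\circ\mathbf b)=(\Delta\phi+\partial_{\mathbf c}\phi)\circ\mathbf b.\tag{10}$$
Locally $\pi=\bar\pi\circ\mathbf b$, and $\partial_{\mathbf c}\bar\pi=d\pi(B)$ is constant. By (10), the fibres of $\bar\pi$ are isoparametric in Euclidean space.

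By [T], each fibre is an open part of some $C\times A$, with $C$ compact and full in a subspace $E$, and $A\subset E^\perp$ affine. If $E\neq0$, then $C$ lies in a round sphere, with centre $o$ say. The field $x-o$ on $C$ is a parallel normal field, so $\langle\mathbf c,x-o\rangle$ is constant on $C$. Fullness gives $\mathbf c\perp E$. This is type (II).

Now let $I\ne\emptyset$. Take $U$ to be a product of connected open sets, and rescale each factor to curvature $\pm1$. Then (8) holds with $c_i=n_i-1$, so $\rho$ is isoparametric on every slice.

**Spheres.** By Münzner's theory [CR], on each $M_i$-slice there is $\theta=\alpha\rho+\beta\in(0,\pi)$, with $\alpha>0$, such that $\cos\theta$ is a CM polynomial of degree $\alpha(n_i-1)$. Moreover
$$h(\rho)=\tfrac\alpha2\big(m_+\cot\tfrac\theta2-m_-\tan\tfrac\theta2\big).$$
The two poles of $h$ adjacent to the interval $\rho(U)$, with their residues, determine $\alpha,\beta,m_\pm$. So these numbers are the same for all slices in all factors.

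A function that lies in a fixed finite-dimensional space in each variable separately lies in the tensor product of those spaces. So $\cos\theta$ is the restriction of a multihomogeneous polynomial $F$. The CM equations are polynomial identities, so they hold everywhere. The levels $F=\pm1$ have codimension at least two, so $L$ lies in a regular level. This is type (IV).

**Hyperbolic spaces.** Since $D_p$ has two different exponents, $h$ is not constant. By Cartan's classification [CR], on each $M_j$-slice some $t=(\rho-\rho_0)/(n_j-1)$ is, up to sign, the distance to a totally geodesic subspace of some codimension $d$. We have
$$(n_j-1)h=(d-1)\coth t+(n_j-d)\tanh t.$$
So $\rho_0$ is the real part of every pole of $h$, and it is the same for all slices.

In the hyperboloid model, $\sinh^2t=\langle\Pi y,y\rangle$ for $y\in M_j$. Here $\Pi$ is the orthogonal projection onto a spacelike $d$-plane, and it depends smoothly on the other variables. Let $v$ run through an orthonormal frame of another factor $M_i$. Then (8) and homogeneity give
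$$\sum_v\langle(\partial_v\Pi)y,y\rangle^2=-4\Big(\frac{n_i-1}{n_j-1}\Big)^2\langle\Pi y,y\rangle\,\langle(1-\Pi)y,y\rangle\qquad\text{for all }y\in\mathbb R^{n_j,1}.$$
The left side is nonnegative, so $\ker\Pi$ contains no spacelike vector. Thus $d=n_j$ and $h=\coth t$. It follows that all $n_j$ equal one number $n$, and that $\cosh t$ is multilinear.

With two factors, $\cosh t=-\langle Ax,y\rangle$ with $A$ a Lorentz transformation. This is type (III).

With more factors, freeze all but three variables. We obtain a bilinear map $A$ with $\langle A(x,z),A(x,z)\rangle=-\langle x,x\rangle\langle z,z\rangle$. For a spacelike unit vector $z$, the map $A(\cdot,z)$ reverses the sign of a form of signature $(n,1)$. This is impossible for $n\ge2$.

**Converse.** Type (II) is isoparametric by (10), because $\mathbf c\perp E$. In types (III) and (IV) the defining function is isoparametric in each variable, with equations independent of the other variables. It is therefore isoparametric for any scaling of the factors. Finally, products of isoparametric submanifolds are isoparametric. ∎

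## 6. Proof of Theorem B

### 6.1. Results used

Let $\delta(1),\dots,\delta(8)=1,2,4,4,8,8,8,8$ and $\delta(j+8)=16\delta(j)$. Let $H$ be the tautological line bundle on real projective space, and put $a=w_1(H)$.

**(F1)** A CM polynomial has degree $g\in\{1,2,3,4,6\}$. Its focal manifolds $f^{-1}(\pm1)$ have codimensions $m_\pm+1$ in the sphere. On a normal plane $f=\mathrm{Re}\,z^g$, so $|x|^2$ does not divide $f$. See [CR].

**(F2)** If $g=3$ or $6$, then $m_+=m_-=m$, with $m\in\{1,2,4,8\}$ or $m\in\{1,2\}$ respectively. For each such pair, $f$ is unique up to sign and congruence [CR, DN, M2]. We also use three further facts.

- The regular levels are flag manifolds whose curvature distributions $E_\alpha$ are indexed by roots. The value of $w_m(E_\beta)$ on a leaf of $E_\alpha$ is the Cartan integer $\langle\beta,\alpha^\vee\rangle$ mod 2 [HPT]. So roots at angle $\pi/3$ give different classes $w_m$.
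- For $g=3$, $f$ is a multiple of the determinant on traceless Hermitian $3\times3$ matrices. Its stabilizer in $O(n+1)$ is the automorphism group of the Jordan algebra. This is $SO(3)$, $Sp(3)/{\pm1}$, $F_4$ for $m=1,4,8$.
- For $(g,m)=(6,1)$, the two focal manifolds are not congruent [M1].

**(F3)** If $g=4$, then either the multiplicities are $\{2,2\}$ or $\{4,5\}$, or one of $\pm f$ is an *FKM polynomial* $|x|^4-2\sum_{i=0}^m\langle P_ix,x\rangle^2$ (see [Ch] and its references). Here $P_0,\dots,P_m$ is a symmetric Clifford system on $\mathbb R^{2l}$, $\delta(m)\mid l$, and $(m_+,m_-)=(m,l-m-1)$.

Put $W=\mathrm{span}\{P_i\}$, and let $E_\pm(P)$ be the $\pm1$-eigenspaces of a unit element $P\in W$. By [FKM, §4]:

- The level $+1$ has normal space $Wx$ at $x$.
- The level $-1$ fibres over the unit sphere of $W$, with fibres the unit spheres of the $E_+(P)$. At $x\in E_+(P)$ its normal space is the orthogonal complement of $(W\cap P^\perp)x$ in $E_-(P)$.
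- If $m\le l-m-1$, the polynomial determines $W$.

**(F4)** The class $H-1$ has order $\delta(j+1)$ in $\widetilde{KO}(\mathbb RP^j)$. Its complexification generates $\widetilde K(\mathbb RP^{13})=\mathbb Z/64$. See [Ad].

**(F5)** For $N\ge5$, the graded ring $\mathcal A=\mathbb R[y_1,\dots,y_N]/(|y|^2)$ is factorial (Klein–Nagata). Let $s$ be the largest power of two less than $N$, so $s\ge N/2$. No nontrivial sum of $s$ squares vanishes in the fraction field $\Bbbk$ (Pfister; see [La, Ch. XI]). Hence totally isotropic subspaces of $\Bbbk^d$ have dimension at most $\max(0,d-s)$.

Since $n_i-1=g_i(m_++m_-)/2$, we have $n_i=n_j$ exactly when $g_i=g_j$. Freezing variables preserves the multi-CM property.

### 6.2. Comparing two factors

On $\Omega=\{|F|<1\}$ put $\theta=\arccos F$ and $e_i=\nabla_i\theta/g_i$. For $j\in\mathbb Z$, let $E^i_j\to\Omega$ be the curvature distribution of the levels in the $i$-th slices with focal distance $(j\pi-\theta)/g_i$. Thus $E^i_{j+g_i}=E^i_j$. Over $Q=\{|F|=1\}$, let $\nu^i$ be the normal bundle of the focal manifolds in the $i$-th slices.

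**Lemma 5.** *We have $\nu^1\cong\nu^2$ and $\mathbb R\oplus E_j^1\cong\mathbb R\oplus E_j^2$. If all $g_i$ are even, these isomorphisms also hold on the product of projective spaces.*

*Proof.* At a point of $Q$, the diagonal blocks of $\mathrm{Hess}\,F$ are $\mp g_i^2\Pi^i$, where $\Pi^i$ projects onto $\nu^i$. Let $S$ be the mixed block. Differentiating $|\nabla_iF|^2=g_i^2(1-F^2)$ twice in the other variable gives
$$S^*S=g_1^2g_2^2\,\Pi^2,\qquad SS^*=g_1^2g_2^2\,\Pi^1.$$
So $S$ is an isomorphism $\nu^2\to\nu^1$.

The $|\nabla_i\theta|$ are constant, so $\nabla_{e_i}e_j=0$. Hence
$$F(\exp(s_1e_1+s_2e_2))=\cos(\theta+g_1s_1+g_2s_2)$$
for small $s$, and by analyticity for all $s$. The maps
$$\exp\Big((j\pi-\theta)\big(\tau e_1/g_1+(1-\tau)e_2/g_2\big)\Big),\qquad0\le\tau\le1,$$
therefore form a homotopy of maps $\Omega\to Q$. At $\tau=1$ the pull-back of $\nu^1$ is $\mathbb R\oplus E^1_j$. At $\tau=0$ the pull-back of $\nu^2$ is $\mathbb R\oplus E_j^2$.

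If the degrees are even, the whole construction descends to the projective spaces. ∎

**Corollary 6.** *Suppose all $n_i=n$ and the common degree is even. Let $\mathbb RP^j\to(\mathbb RP^n)^k$ avoid $\{|F|=1\}$, with first component homotopic to the linear inclusion and second component constant. Then $\delta(j+1)\mid n+1$. In particular,*
$$\delta(\min(m_+,m_-)+1)\mid n+1.\tag{11}$$

*Proof.* Sum the isomorphisms of Lemma 5 over one period. This shows that the tangent bundles of the first two factors are stably isomorphic over $\{|F|<1\}$. So $(n+1)(H-1)=0$ on $\mathbb RP^j$, and (F4) applies. For $j=\min m_\pm$, general position moves $\mathbb RP^j$ off both focal manifolds of a slice. ∎

### 6.3. Unequal dimensions

**Proposition 7.** *If $k=2$ and $n_1<n_2$, then $(n_1,n_2)$ is $(2,3)$, $(4,7)$ or $(8,15)$, and $F$ is equivalent to $\langle x,\chi(y)\rangle$.*

*Proof.* By Lemma 5, the Stiefel–Whitney classes of $E^i_j$ have period $\gcd(g_1,g_2)$ in $j$. Suppose exactly one degree $g$ is divisible by 3. Then this period divides $g/3$, contrary to (F2). So $(g_1,g_2)$ is $(1,2)$, $(1,4)$, $(2,4)$ or $(3,6)$. Put $r=|y|^2$ and $N=n_2+1$.

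*Case $(1,2)$.* Here $F=\sum x_i\langle P_iy,y\rangle$ for a Clifford system of $n_1+1$ matrices on $\mathbb R^{2n_1}$. So $\delta(n_1)\mid n_1$ and $n_1\in\{2,4,8\}$. These are the systems that define the Hopf maps.

*Case $(1,4)$, and case $(3,6)$ with $m=2$.* In the first case $N=4n_1-2$. In the second, $N=14$ and $n_1=7$. In both, $s\ge n_1+1$ in (F5). For a fixed unit vector $x$, the Euclidean gradient satisfies $|\nabla_xF|^2=g_1^2r^{g_2}$. So $\nabla_xF\equiv0\pmod r$. By Euler's identity $r$ divides $F(x,\cdot)$, contrary to (F1).

*Case $(3,6)$ with $m=1$.* The connected family $F(x,\cdot)$ contains a polynomial $f$ together with $-f$. By (F2), the orbits of $f$ and $-f$ are disjoint compact sets whose union contains the family. This is impossible.

*Case $(2,4)$.* Here $N=2n_1\geq 6$, and $F=\langle P(y)x,x\rangle$ with $P$ symmetric and $P^2=r^4$. Modulo $r$, the image of $P$ is totally isotropic. By (F1) and (F5), $P$ has rank one over $\Bbbk$. By factoriality, $P\equiv c\,vv^T$ with $c\in\mathcal A$ and $v\in\mathcal A^{n_1+1}$ homogeneous, and $|v|^2\equiv0$.

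The vector $v$ cannot be constant. It cannot be linear either, since it would then give an injective linear map $\mathbb R^{2n_1}\to\mathbb R^{n_1+1}$. So $v$ is quadratic and $c$ is constant.

Thus, up to sign, $f=F(x,\cdot)$ equals $b^2+rb'$, where $b,b'$ are quadratic forms and $b\neq0$ is harmonic. Modulo $r$, the CM equations become
$$4b^2(|\nabla b|^2+4b')\equiv0,\qquad 2|\nabla b|^2+(2N+8)b'\equiv0.$$
So $b'\equiv0$, and $f=b^2+\text{const}$ on the sphere. The minimum set of $f$ is then $\{b=0\}$. It has codimension one because $b$ is indefinite. This contradicts $m_\pm\ge1$. ∎

### 6.4. Equal dimensions

Let all $n_i=n$ and all $g_i=g$, and put $N=n+1$.

**Proposition 8.** *If $g\in\{3,6\}$, then $n=7$. If $g=4$, then $n\in\{7,15,31\}$.*

*Proof.* We may take $k=2$.

**Degree 6.** The case $m=2$, $N=14$ violates (11).

**Degree 3.** The rule $x\otimes y\mapsto F(x,y)$ defines a Cartan cubic on each fibre of $NH\to\mathbb RP^n$. So the structure group of $NH$ reduces to the stabilizer in (F2). The case $N=5$ is impossible because $w_1(5H)\ne0$. The case $N=26$ is impossible because $w_2(26H)\neq0$ and $F_4$ is simply connected.

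Let $N=14$. Since $w_2(14H)\ne0$, the obstruction to lifting the structure group to $Sp(3)$ is $a^2$. This is the reduction of $c_1(H_{\mathbb C})$. So the structure lifts to $(Sp(3)\times U(1))/{\pm1}$, with associated line bundle $H_{\mathbb C}$.

The complexified Jordan algebra is $\Lambda^2\mathbb C^6$. We therefore get a complex bundle $\mathcal B$ of rank 6 with
$$\Lambda^2\mathcal B=(1+14H_{\mathbb C})\otimes H_{\mathbb C}=H_{\mathbb C}+14.$$
In $K$-theory write $\mathcal B=(6-t)+tH_{\mathbb C}$. Then (F4) gives $t(6-t)\equiv1$, that is, $(t-3)^2\equiv8\pmod{64}$. This has no solution.

**Degree 4, first bound.** By (11), the multiplicities are not $\{2,2\}$ (where $N=10$) or $\{4,5\}$ (where $N=20$). Fix $y$. After a change of sign, $F(\cdot,y)$ is an FKM polynomial, with parameters $m$ and $l=N/2\geq3$.

Let $Q_\pm\subset\mathbb RP^n$ be its focal manifolds. Let $\mathbb P\cong\mathbb RP^{l-1}$ be a fibre of $Q_-\to S^m$. Since $Q_-$ has codimension $l-m$, a subspace $\mathbb RP^{l-m-1}\subset\mathbb P$ can be pushed off $Q_-$ along a nowhere zero normal field. So Corollary 6 gives $\delta(l-m)\mid2l$. We also have $\delta(m)\mid l$.

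Let $2^v$ be the largest power of two dividing $l$. For $v=0,1,2,3,4$ these two conditions give $l\le3,6,12,17,19$ respectively. For $v\ge5$ they give $l\le4v+6<2^v$, which is absurd. So either $l\in\{4,8,16\}$, as claimed, or $l=3m$ with $m\in\{1,2,4\}$.

**Degree 4, exclusion of $l=3m$.** Each $F(x,\cdot)$ is $\epsilon=\pm1$ times an FKM polynomial with the same $m$. For $m=2,4$ we have $\epsilon=1$, because $\delta(2m-1)\nmid l$. For $m=1$, the FKM level $-1$ is the nonorientable manifold $(S^1\times S^2)/{\pm1}$, while the level $+1$ is orientable. So $\epsilon$ is independent of $x$.

By (F3) and compactness, the Clifford spans of the $F(x,\cdot)$ form a vector bundle $W\to\mathbb RP^n$ of rank $m+1$. Suppose $m=1$ and $\epsilon=-1$. Then $\nu^1\cong\nu^2\cong W$ over $\{F(\cdot,y)=-1\}\subset S^5$. But $W$ is orientable over $S^5$, and $\nu^1$ is not. So $\epsilon=1$ in all cases.

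Over $Q_+$, the bundle $W\cong\nu^2\cong\nu^1$ is trivial. The subspace $\mathbb RP^m$ can be moved off $Q_-$, and hence into $Q_+$. So $w_j(W)=0$ for $1\le j\le m$.

Over $\mathbb P$ there is a unique unit section $P$ of $W$ with $Py=y$. Its orthogonal complement has rank $m$, so $w(P^\perp)=1$. The normal bundle of $\mathbb P$ is $lH$ in $\mathbb RP^n$, and it is trivial in $Q_-$. Thus (F3) and Lemma 5 give
$$w(E_-(P))=w(\nu^2)=w(\nu^1)=(1+a)^l.$$

By Leray–Hirsch, the mod 2 cohomology of the sphere bundle of $W|_{\mathbb P}$ is generated over $H^*(\mathbb P)$ by $1$ and the class dual to the section $P$. This class pulls back to $w_m(P^\perp)=0$ under $P$, and to $0$ under $-P$. So the two sections induce the same map in mod 2 cohomology. Therefore
$$w(E_+(P))=w(E_-(-P))=(1+a)^l.$$
Since $E_+(P)\oplus E_-(P)$ is trivial, $(1+a)^{6m}=1$ on $\mathbb RP^{3m-1}$. This is false in degree $2m$. ∎

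**Proposition 9.** *If $g=2$ and $n\notin\{3,7,15\}$, then $k=2$ and $\pm F$ has the form (b).*

*Proof.* Freeze all but two variables, and put $R=\frac12(|x|^2|y|^2+F)$. In each variable, $R$ is the quadratic form of an orthogonal projection of rank $p=m_-+1$. After changing the sign of $F$ if necessary, $2\le p\le q:=N-p$.

Since $q\ge N/2$, the relation $\delta(q)\mid N$ would force $N\in\{4,8,16\}$. So $\delta(q)\nmid N$.

Put $z=(x,y)$. Then $|\nabla R|^2=4R|z|^2$ and $\Delta R=2p|z|^2$. It follows that $f=|z|^4-8R$ is a CM quartic on $\mathbb R^{2N}$ with multiplicities $(p-1,q)$.

These multiplicities are unequal. They are not $(4,5)$, because (11) gives $\delta(p)\mid N$. Also $-f$ is not FKM, because $\delta(q)\nmid N$. By (F3),
$$4R=\sum_{i=1}^p\langle P_iz,z\rangle^2$$
for a Clifford system $P_1,\dots,P_p$. Each summand vanishes when $x=0$ or $y=0$. So $\langle P_iz,z\rangle=2\langle E_ix,y\rangle$, and the Clifford relations give (b).

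Suppose there is a third variable, and keep it frozen. The map $[x]\mapsto([x],[E_1x])$ takes values in the submanifold $\{R=1\}$, which has codimension $q$. Its restriction to $\mathbb RP^{q-1}$ can be pushed into $\{|F|<1\}$. Apply Corollary 6 to the first and third variables. This gives $\delta(q)\mid N$, a contradiction. ∎

### 6.5. Conclusion

**Equal dimensions $n\notin\{3,7,15,31\}$.** Propositions 8 and 9 leave only (b) and the case $g=1$. If $g=1$ and $k=2$, then $F=\langle Ax,y\rangle$ with $A$ orthogonal, which is (a). If $g=1$ and $k\ge3$, we get a bilinear norm-multiplicative product on $\mathbb R^{n+1}$. This contradicts Hurwitz's theorem.

**Unequal dimensions.** By Proposition 7 the dimensions are $l$ and $2l-1$, with $l\in\{2,4,8\}$. The corresponding degrees are 1 and 2.

Let $l=4$ or $8$. By hypothesis only one variable $z$ lies in $S^{2l-1}$. Suppose two variables lie in $S^l$, and freeze any others. Then $F=\langle A(z)x,y\rangle$, with $A$ quadratic and $AA^T=A^TA=|z|^4$. As in case $(2,4)$ of Proposition 7, $A\equiv c\,vw^T\not\equiv0$ modulo $|z|^2$, where $v$ and $w$ are isotropic and so each has degree at least two. This is impossible. Hence $k=2$, and $F$ is (c).

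It remains to treat products of copies of $S^2$ and $S^3$. In the two inductions below we allow $k=1$.

**Multiplicities $(1,1)$.** We prove (e) by induction on the number of $S^3$-variables. If there are none, Hurwitz's theorem gives $k\le2$, and $F=\langle a,b\rangle$.

Otherwise choose a variable $q\in S^3$. Identify the harmonic quadratic forms on $\mathbb H$ with $\mathrm{Im}\,\mathbb H\otimes\mathrm{Im}\,\mathbb H$ through $a\otimes b\mapsto\langle a,qb\bar q\rangle$. The CM quadratics of multiplicities $(1,1)$ are the decomposable unit tensors. By unique factorization, $F=\langle a,qb\bar q\rangle$, where $a$ and $b$ are multihomogeneous polynomials in the other variables.

We have $|a|^2|b|^2=\prod|x_i|^{2g_i}$, and each $|x_i|^2$ is irreducible. So we may normalize $|a|=|b|=1$ on the spheres. Neither $a$ nor $b$ can be linear in an $S^3$-variable, since there is no linear isometry $\mathbb R^4\to\mathbb R^3$. Hence each variable occurs in exactly one of them.

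With a new variable $v\in S^2$, the polynomial $\langle a,v\rangle$ is multi-CM, because for fixed $v$ it is a restriction of $F$. It has fewer $S^3$-variables than $F$. By induction, after orthogonal changes of variables, $a=q'a_0\bar q'$. Here $q'$ is a product of $S^3$-variables, and $a_0$ is a variable or a constant. Likewise $b=q''b_0\bar q''$. So $F$ has the form (e), with the product $\bar q'qq''$.

**Degree one on $(S^3)^k$.** Write $F=\langle q_1,Aq_2\rangle$, where $A$ is orthogonal and depends multilinearly on the other variables. After conjugating $q_2$ if necessary, $A\in SO(4)$. So $Aq=aqb$, and $A$ is a decomposable tensor in $\mathbb H\otimes\mathbb H=\mathrm{End}(\mathbb R^4)$.

As above, $a$ and $b$ can be chosen multilinear in disjoint sets of variables, and of unit length. Apply the induction hypothesis to $\langle a,v\rangle$ and $\langle b,v\rangle$, with $v\in S^3$. After orthogonal changes of variables, each of $a$ and $b$ is a constant or the product of its variables. Hence $F=\mathrm{Re}(\bar q_1aq_2b)$ has the form (d). ∎
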